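\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tK}{\tilde{K}}
\newcommand{\tC}{\tilde{C}}
\newcommand{\bs}{\backslash}
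\newcommand{\LL}{\mathrm{L}^2}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lef}{Lef}

\title{The Complete Ramanujan Property for Bruhat--Tits Buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ramanujan complex, affine building, tempered representation, base change, minimal representation}

\begin{document}

\begin{abstract}
Let $G$ be an absolutely simple adjoint group of rank at least $2$ over a non-archimedean local field. We prove that the Bruhat--Tits building of $G$ has a finite $G$-quotient which is \emph{completely Ramanujan} if and only if $G$ is of type $A$, in which case it has an infinite tower of such quotients. This completes a theorem of First, who constructed them for inner forms of $\mathrm{PGL}_n$ in positive characteristic.

The existence statement covers inner and outer forms in every characteristic, also in rank $1$, and does not use the endoscopic classification. The non-existence statement applies to every lattice and every remaining type. For $D_4$ and $E_6$, it is derived from the minimal representations of $E_7$ and $E_8$.
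\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A finite regular graph is \emph{Ramanujan} when its nontrivial eigenvalues belong to the spectrum of its covering tree. The infinite families of Lubotzky, Phillips and Sarnak \cite{LPS}, Margulis \cite{Mar88} and Morgenstern \cite{Mor} are arithmetic quotients of the tree of $\mathrm{PGL}_2$. Cartwright, Sol\'e and \.Zuk \cite{CSZ} carried the definition over to the building of $\mathrm{PGL}_n$, and examples in positive characteristic were given by Lubotzky, Samuels and Vishne \cite{LSV} and by Li \cite{Li}.

These works concern operators on vertices. First \cite{Fir} introduced a notion that takes account of the operators on cells of all dimensions, on flags, and on arbitrary finite configurations. Let $\bG$ be an absolutely simple adjoint isotropic group over a non-archimedean local field $F$, let $G=\bG(F)$, and let $\cB$ be its building. By \cite[Th.~6.22]{Fir}, a finite $G$-quotient $\Gamma\bs\cB$ is \emph{completely Ramanujan} in his sense exactly when
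\begin{itemize}
\item[(R)] every irreducible subrepresentation of $\LL(\Gamma\bs G)$ is tempered or finite-dimensional.
\end{itemize}
We use the same name for any cocompact lattice $\Gamma$ satisfying (R). The main theorem of that paper \cite[Th.~7.22]{Fir} supplies infinitely many completely Ramanujan quotients when $G=\mathrm{PGL}_m(D)$, with $D$ a central division $F$-algebra, and $F$ has positive characteristic.

\medskip

Later constructions use unitary groups over number fields. Groups in three variables were treated by Evra and Parzanchevski \cite{EP} and by Evra, Feigon, Maurischat and Parzanchevski \cite{EFMP}. Dalal, M\'inguez and Zou \cite{DMZ} obtained Ramanujan complexes of every rank, in the sense of Iwahori-fixed vectors, from unitary groups of division algebras. As they explain, their proof depends on the endoscopic classification, parts of which are unpublished, and does not extend to function fields. All of these groups are of type $A$.

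In the opposite direction, Burger, Li and Sarnak \cite{BLS} showed that subgroups can force non-tempered spectrum once the level is allowed to grow, and non-Ramanujan quotients are constructed in \cite[\S6]{LSV}. Results of this kind do not rule out a well-chosen lattice. Indeed, in type $A$ both kinds of lattices occur.

\medskip

We determine the groups of higher rank for which the conclusion of First's theorem holds (Theorem~\ref{TH:main}):
\begin{itemize}
\item \emph{If $\bG$ is of type $A$, inner or outer, and $F$ has any characteristic, then $\cB$ has an infinite tower of finite completely Ramanujan $G$-quotients.}
\item \emph{If $\bG$ is of any other type and $\dim\cB\geq 2$, then no cocompact lattice in $G$ is completely Ramanujan.}
\end{itemize}
The groups of rank $1$ that are not of type $A$ remain open, and the second statement concerns the complete Ramanujan property only; see \ref{subsec:limits}.

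\medskip

Let us say where the proofs come from. For existence we use unitary groups of division algebras, like \cite{DMZ} and, much earlier, Clozel \cite{Clo}. Instead of transferring representations, we match the fixed points of one Hecke correspondence with those of a twisted correspondence on the unit group of the algebra. This follows the ideas of Kottwitz \cite{Kot86} and Labesse \cite{Lab} on base change, but we make the matching explicit, so that it works at wildly ramified places and for inseparable elements. The resulting eigenvalue bounds are then read off from the theorems of Lafforgue \cite{Laf} and of Harris and Taylor \cite{HT}.

For non-existence we keep the lattice fixed and let the level grow at the place of the building. In most types we write down an eigenfunction supported near a closed orbit of a subgroup $H$. It is a microlocalized vector in the spirit of \cite{NV}, and the condition on $H$ is related to the criterion of Benoist and Kobayashi \cite{BK} for temperedness of $\LL(G/H)$. In types $D_4$ and $E_6$ the subgroups we would need may not be defined over the number field. There we restrict the minimal automorphic representations of Kim \cite{Kim} and Gan \cite{Gan}; such restrictions appear, for particular groups over $\Q$, in \cite{Wei} and \cite{Pol2}. The difficulty is to show that the restriction is nonzero for every lattice. We do this with the orbit closure theorem of Benoist and Quint \cite{BQ}.

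\medskip

Chapter~\ref{sec:eigen} translates temperedness into bounds on eigenvalues. Chapter~\ref{sec:A} treats type $A$. Chapter~\ref{sec:orbits} treats the other types apart from $D_4$ and $E_6$, which are the subject of Chapter~\ref{sec:minimal}. The main theorem is assembled in Chapter~\ref{sec:main}.

\section*{Notation}

The field $F$ has uniformizer $\varpi$ and a residue field with $q$ elements. Algebraic groups are written in boldface, their groups of $F$-points in italics, and their Lie algebras over $F$ in gothic letters. Groups act on functions by right translation. For a compact group $K$, we write $e_K$ for averaging over $K$.

If $k$ is a global field, then $\A$ is its adele ring, $\A_f$ is the ring of finite adeles, and $\A_f^\eta$ omits the place $\eta$. In positive characteristic, all archimedean objects are taken to be trivial.

A cocharacter $\mu$, defined over $F$, splits each algebraic representation as $V=V^-\oplus V^0\oplus V^+$ according to the sign of the weights. We put $\delta_V=|\det(\mu(\varpi)|_{V^+})|^{-1}$. A lattice is \emph{graded} if it is the sum of its intersections with the weight spaces.

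\section{Eigenvalues and Temperedness}\label{sec:eigen}

This short chapter reduces both halves of the main theorem to statements about operators attached to cocharacters.

\medskip

Let $\bG$ be a connected reductive $F$-group with a cocharacter $\mu$. Put $a=\mu(\varpi)$ and $\delta=\delta_\fg$. Let $U^\pm$ be the unipotent subgroups with Lie algebras $\fg^\pm$, and let $M$ be the centralizer of $\mu$. A compact open subgroup $J$ is \emph{adapted} to $\mu$ if it is the product, in any order, of $J^\pm=J\cap U^\pm$ and $J^0=J\cap M$, and if $aJ^+a^{-1}\subseteq J^+$ and $a^{-1}J^-a\subseteq J^-$. The Hecke operator $\cT_a=\sum_{g\in JaJ/J}g$ then acts on $J$-fixed vectors as $\delta e_Ja$, and $\cT_a^j=\cT_{a^j}$ for $j\geq1$.

We need two results of Casselman; see \cite[\S4.1]{Cas} and \cite[Pr.~III.2.2]{Wal}. Let $V$ be an irreducible unitary representation, and let $V_{U^+}$ be the unnormalized Jacquet module of its smooth part.
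\begin{enumerate}
\item[(C1)] The nonzero eigenvalues of $\cT_a$ on $V^J$ are the eigenvalues of $\delta a$ on $(V_{U^+})^{J^0}$.
\item[(C2)] $V$ is tempered if and only if, for every $\mu$, all eigenvalues of $a$ on $V_{U^+}$ have absolute value at most $\delta^{-1/2}$.
\end{enumerate}
In the next two lemmas, the adjoint group of $\bG$ is absolutely simple.

\begin{lem}\label{LM:sufficient}
Suppose that each cocharacter has a positive multiple $\mu$ with the following property: for arbitrarily small adapted $J$, every eigenvalue $\lambda$ of $\cT_a$ on $V^J$ satisfies $|\lambda|\leq\delta^{1/2}$ or $|\lambda|=\delta$. Then $V$ is tempered or one-dimensional.
\end{lem}

\begin{proof}
If $V$ is not tempered, then (C1) and (C2) give such a $\mu$, necessarily non-central, and an eigenvalue with $|\lambda|>\delta^{1/2}$. Hence $|\lambda|=\delta$, and the eigenvector $v$ satisfies $|\langle a^jv,v\rangle|=\|v\|^2$ for all $j\geq1$. The Howe--Moore Theorem implies that $\dim V=1$.
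\end{proof}

\begin{lem}\label{LM:obstruction}
Let $\Gamma\leq G$ be a cocompact lattice, and let $U_0$ be a compact open subgroup of $U^+$ with $aU_0a^{-1}\subseteq U_0$. Suppose that a nonzero locally constant function $f$ on $\Gamma\bs G$ satisfies
\begin{equation}\label{EQ:bad}
e_{U_0}af=\lambda f,\qquad \delta^{-1/2}<|\lambda|<1 .
\end{equation}
Then $\Gamma$ is not completely Ramanujan.
\end{lem}

\begin{proof}
Let $v\neq0$ be the projection of $f$ to an irreducible summand $V$ of $\LL(\Gamma\bs G)$. By induction, $a^je_{a^{-j}U_0a^j}v=e_{U_0}a^jv=\lambda^jv\neq0$. The groups $a^{-j}U_0a^j$ exhaust $U^+$, so $v$ has nonzero image in $V_{U^+}$, and $a$ multiplies this image by $\lambda$. By (C2), $V$ is not tempered. If $V$ were finite-dimensional, then $U^+$ would act trivially on it and we would have $|\lambda|=1$.
\end{proof}

\section{Groups of Type $A$}\label{sec:A}

In this chapter $\bG$ is an adjoint $F$-group of type $A_{n-1}$. We extend it to a unitary group over a global field, and compare Hecke eigenvalues on that group with eigenvalues on the unit group of a division algebra.

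\subsection{Unitary Groups}

By \cite[\S26]{KMRT}, $\bG$ is the projective unitary group of an Azumaya algebra $A$ of degree $n$ with unitary involution over a quadratic \'etale $F$-algebra $F'$. The inner forms correspond to $F'=F\times F$.

Choose a global field $k$ with a place $\eta$ such that $k_\eta=F$, and a separable quadratic extension $k'/k$ with $k'_\eta=F'$. Its nontrivial automorphism is denoted by a bar. In characteristic $0$, we take $k$ totally real of degree $d$ and $k'$ totally imaginary. In positive characteristic, we extend the quadratic character of $k'/k$ to an idele class character $\omega$ of $k'$. It has finite order, because the quotient of the two idele class groups is profinite. Conditions on $\omega$ are to be ignored in characteristic $0$.

Let $\theta\neq\eta$ be a finite place that splits in $k'$ and at which $\omega$ is unramified. Let $\Delta$ be the central simple $k'$-algebra of degree $n$ with $\Delta_\eta\cong A$, with invariants $\pm1/n$ at the places above $\theta$, and split elsewhere. This is a division algebra with trivial corestriction, so it has a unitary involution $*$. After twisting by a hermitian element chosen by weak approximation, $*$ is positive at the real places and is isomorphic to the given involution at $\eta$. Put
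\[
\sigma(x)=(x^*)^{-1},\qquad \bU=\{x\in\Delta^\times : \sigma(x)=x\}.
\]
The adjoint group of $\bU_F$ is $\bG$. Let $K_\theta\leq\bU(k_\theta)$ be the group of unitary elements in the maximal order of $\Delta_\theta$.

\begin{thm}\label{TH:A}
Let $K^\eta$ be a compact open subgroup of $\bU(\A_f^\eta)$ containing $K_\theta$. Every irreducible $\bU(F)$-subrepresentation of $\LL(\bU(k)\bs\bU(\A_f)/K^\eta)$ is tempered or one-dimensional.
\end{thm}

The proof occupies the rest of the chapter. Fix a non-central cocharacter $\mu$ of $\bU_F$ that is divisible by the order of $\omega$. Put $b=\mu(\varpi)$ and $a=b^2$. Since $\Delta_\eta=\mathrm{Lie}(\bU_F)\otimes_FF'$, the number $\delta$ attached to $a$ in $\bU(F)$ equals the one attached to $b$ in $\Delta_\eta^\times$.

\subsection{Local Matching}

For $s\in\Delta_v^\times$, put $\gamma(s)=\sigma(s)s$. Then $\gamma(x^*sx)=x^{-1}\gamma(s)x$ and $\gamma(s)^*s\gamma(s)=s$. By the \emph{polynomial} of an element we mean its reduced characteristic polynomial. If $P$ is the polynomial of some $\gamma(s)$ or of a unitary element, then the bar extends to $R_P=k'_v[T]/(P)$ by $\bar T=T^{-1}$. Any $c\in R_P^\times$ with $c/\bar c=T$ gives a bijection
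\begin{equation}\label{EQ:pairs}
s\ \longleftrightarrow\ (h,\gamma),\qquad \gamma=\gamma(s),\quad s=h\,c(\gamma).
\end{equation}
Here $\gamma$ has polynomial $P$, the element $h$ is invertible and hermitian, and $\gamma^*h\gamma=h$. This follows from the identity $c(\gamma)^*y=y\,\bar c(\gamma)$, valid whenever $\gamma^*y\gamma=y$. Replacing $s$ by $x^*sx$ replaces $(h,\gamma)$ by $(x^*hx,x^{-1}\gamma x)$.

\medskip

Next we choose the level. Take a finite set $S$ of finite places, with $\eta\in S$ and $\theta\notin S$, such that the following hold at each finite $v\notin S$. The character $\omega$ is unramified. The algebra $\Delta_v$ has a $*$-stable maximal order $\cO_v$, almost always the completion of one fixed order, whose unitary elements lie in $K^\eta$. Finally, either $v$ splits in $k'$, or $v$ is inert, its residue field has at least $n$ elements, and $(\cO_v,*)$ is a matrix ring with conjugate transposition. For these $v$, let $\tK_v=\cO_v^\times$.

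For $v\in S$, choose a $k_v$-basis of $k'_v$ of the form $t,\bar t$, and a lattice $\cL_v$ in the space of hermitian elements, graded by $\mu$ when $v=\eta$. For a large integer $r$, put
\[
\fa_v=\varpi_v^r(t\cL_v\oplus\bar t\cL_v),\qquad \tK_v=1+\fa_v,\qquad c^0(T)=\frac{tT-\bar t}{t-\bar t}.
\]
For all finite $v$, let $K_v=\tK_v\cap\bU(k_v)$, and write $K=\prod K_v$ and $\tK=\prod\tK_v$. When $r$ is large, $\tK_v$ is a $\sigma$-stable group, $K_v\subseteq K^\eta$ for $v\neq\eta$, and $\tK_\eta$ and $K_\eta$ are adapted to $\mu$. For $v\in S$, the values of $c^0$ on eigenvalues of elements of $\tK_v$ tend to $1$ as $r$ grows. We may therefore assume that $\omega_v$ is trivial on every element of $k'_v$ that is a product of at most $n$ such values.

Given $j\geq1$, let $C_\eta=K_\eta a^jK_\eta$ and $\tC_\eta=\tK_\eta b^j\tK_\eta$. For $v\neq\eta$, let $C_v=K_v$ and $\tC_v=\tK_v$. Write $C=\prod C_v$ and $\tC=\prod\tC_v$.

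\begin{lem}\label{LM:matching}
Let $r$ be large, independently of $j$. For each polynomial $P$ of an element of $C_v$, one can choose $c_v\in R_P^\times$ with $c_v/\bar c_v=T$ so that:
\begin{enumerate}
\item[(i)] $c_v(\gamma)\in\tC_v$ for all $\gamma\in C_v$.
\item[(ii)] Every $s\in\tC_v$ equals $x^*c_v(\gamma)x$ for some $x\in\tK_v$ and $\gamma\in C_v$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $v\notin S$. Take $c_v=t+\bar tT$, where $t=(1,0)$ if $v$ splits, and otherwise $t$ is a unit for which $P(-t/\bar t)$ is a unit. Such a $t$ exists because $t/\bar t$ takes more than $n$ values in the residue field. Then $c_v(\gamma)\in\cO_v^\times$ for all $\gamma\in\cO_v^\times$ with polynomial $P$, which gives (i). If $s\in\cO_v^\times$ and $\gamma=\gamma(s)$, then $h=s\,c_v(\gamma)^{-1}$ is a hermitian unit, so $h=x^*x$ with $x\in\cO_v^\times$. Now $x\gamma x^{-1}\in K_v$ and $s=x^*c_v(x\gamma x^{-1})x$.

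Suppose that $v\in S-\{\eta\}$, and take $c_v=c^0(T)$. Let $\approx$ denote equality up to $O(\varpi_v^{2r})$; for large $r$ such errors lie in $\varpi_v\fa_v$. Let $Y,Z\in\varpi_v^r\cL_v$. If $\gamma=1+tY+\bar tZ$ is unitary, then $Y+Z\approx0$, so $c^0(\gamma)\approx1+tY$. This proves (i). If $s=1+tY+\bar tZ$, then $\gamma(s)\approx1+(t-\bar t)(Y-Z)$, so $c^0(\gamma(s))\approx1+t(Y-Z)$. Thus $h=s\,c^0(\gamma(s))^{-1}$ lies in $\tK_v$. Being hermitian, it has the form $1+(t+\bar t)Y'$ with $Y'\in\varpi_v^r\cL_v$. The element $x=1+tY'$ satisfies $x^*x\approx h$, and successive approximation gives $x\in\tK_v$ with $x^*x=h$. Part (ii) follows as before.

Finally, let $v=\eta$. Write $(J,\beta)$ for $(\tK_\eta,b^j)$ or $(K_\eta,a^j)$. We claim that every element of $J\beta J$ can be moved into $\beta J^0$ by a transformation $s\mapsto x^*sx=\sigma(x)^{-1}sx$ with $x\in J$. Let $J_i$ be the subgroup obtained by replacing $r$ with $r+i$. It is normal and adapted, $J_i/J_{i+1}$ is abelian, and
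\[
\beta J_i^+\beta^{-1}\subseteq J_{i+1}^+,\qquad \beta^{-1}J_i^-\beta\subseteq J_{i+1}^- .
\]
An element of $J_i\beta J^0J_i$ lies in $u\beta J^0u'$ with $u\in J_i^+$ and $u'\in J_i^-$. Transforming by $\sigma(u)$ moves it into $\beta J^0u'\sigma(u)\subseteq J_{i+1}\beta J^0u'J_{i+1}$. Transforming by $u'^{-1}$ then moves it into $J_{i+1}\beta J^0J_{i+1}$. The process converges, proving the claim.

Write $\mu(z)=\sum_iz^ie_i$ with orthogonal idempotents $e_i\in\Delta_\eta$, so that $e_i^*=e_{-i}$. If $\gamma=a^j\gamma_0$ with $\gamma_0\in\tK_\eta^0$, then the eigenvalues of $\gamma$ on $e_i$ have the valuation of $\varpi^{2ij}$. Hence $e_i$ is the value at $\gamma$ of the idempotent $\epsilon_i\in R_P$ that selects the roots of this valuation. Put
\[
\beta_P=\sum_i\varpi^{ij}\epsilon_i,\qquad c_\eta=\beta_P\,c^0(\beta_P^{-2}T).
\]
Then $\bar\beta_P=\beta_P^{-1}$, so $c_\eta/\bar c_\eta=T$, and $c_\eta(a^j\gamma_0)=b^jc^0(\gamma_0)$. By the claim, (i) and (ii) follow from the previous case applied in the centralizer of $\mu$.
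\end{proof}

\begin{cor}\label{CR:local}
Let $P$ be as in Lemma~\ref{LM:matching}, and let $s$ correspond to $(h,\gamma)$ under \eqref{EQ:pairs} with $c=c_v$. Then the natural map
\[
\{y\in\Delta_v^\times: y^*hy=1,\ y^{-1}\gamma y\in C_v\}/K_v\ \longrightarrow\ \{x\in\Delta_v^\times: x^*sx\in\tC_v\}/\tK_v
\]
is a bijection.
\end{cor}

\begin{proof}
The map is well defined by (i), because $y^*sy=c_v(y^{-1}\gamma y)$. It is injective because $K_v=\tK_v\cap\bU(k_v)$. By (ii), each coset on the right contains an $x$ with $x^*sx=c_v(\gamma')$ and $\gamma'\in C_v$. Then \eqref{EQ:pairs} gives $x^*hx=1$ and $x^{-1}\gamma x=\gamma'$.
\end{proof}

\subsection{The Spectrum of the Division Algebra}

Let $\Delta^1_\A$ be the group of adelic units whose reduced norm has absolute value $1$. Put $\tK_\infty=\bU(k_\infty)$ and
\[
X=\bU(k)\bs\bU(\A_f)/K,\qquad \tilde X=\Delta^\times\bs\Delta^1_\A/\tK\tK_\infty .
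\]
In both quotients the rational points act freely. Indeed, the stabilizers are finite and embed in $\tK_\eta$. In characteristic $0$ this group is torsion-free for large $r$. In characteristic $p$ it is pro-$p$, while $\Delta^\times$ has no $p$-torsion. Thus $\tilde X$ is a closed locally symmetric manifold, and a finite set in positive characteristic.

The involution $\sigma$ commutes with the Hecke operator $\cT_b$ of $\tK_\eta b\tK_\eta$. Put
\[
\Lef(j)=\sum_i(-1)^i\tr\big(\sigma\cT_b^j\mid H^i(\tilde X,\C)\big).
\]

\begin{lem}\label{LM:spectral}
For $j\geq1$, $\Lef(j)$ is a fixed linear combination of powers $\lambda^j$, where each $\lambda$ satisfies $|\lambda|\leq\delta^{1/2}$ or $|\lambda|=\delta$.
\end{lem}

\begin{proof}
The cohomology decomposes according to unitary automorphic representations $\Pi$ of $\Delta_\A^\times$ having $\tK$-fixed vectors. In characteristic $0$ this is Matsushima's formula; there $\Pi_\infty$ has the infinitesimal character of the trivial representation, and only $\sigma$-stable $\Pi$ contribute to the trace. By (C1) and (C2), it is enough to show that for each contributing $\Pi$, the component $\Pi_\eta$ is tempered or one-dimensional. We argue as in \cite[Th.~7.22]{Fir}.

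Let $\Pi'$ be the discrete automorphic representation of $\mathrm{GL}_n$ over $k'$ corresponding to $\Pi$ under the Jacquet--Langlands correspondence \cite{Bad,BR}. At a place $w$ above $\theta$, the component $\Pi_w$ is a character, since it has a vector fixed by the units of the maximal order. Hence $\Pi'_w$ is a character or a twist of the Steinberg representation \cite[Pr.~7.15]{Fir}. In the first case $\Pi'$ and $\Pi$ are one-dimensional, by strong approximation.

In the second case $\Pi'$ is cuspidal, because residual representations have no generic local components \cite{MW89}. It is then tempered at all finite places. In positive characteristic this is \cite[Th.~VI.10]{Laf}. In characteristic $0$ it is \cite[Cor.~VII.1.11]{HT}, which applies to conjugate self-dual cohomological cuspidal representations over a CM field that are square-integrable at some finite place. The local correspondence preserves temperedness \cite[Th.~7.13]{Fir}, so $\Pi_\eta$ is tempered.
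\end{proof}

\subsection{Counting Fixed Points}

\begin{prp}\label{PR:comparison}
For all $j\geq1$ we have $\Lef(j)=\kappa\tr(\cT_a^j\mid\C^X)$, where $\kappa=1$ in positive characteristic and $\kappa=2^{nd-1}$ in characteristic $0$.
\end{prp}

\begin{proof}
The trace on the right is the cardinality of
\[
\mathcal F=\bU(k)\bs\{(\gamma,y)\in\bU(k)\times\bU(\A_f)/K : y^{-1}\gamma y\in C\}.
\]
The correspondence $\sigma\cT_b^j$ is locally given by isometries. By the Lefschetz formula, $\Lef(j)$ is the Euler characteristic of its fixed set
\[
\tilde{\mathcal F}=\Delta^\times\bs\{(s,x)\in\Delta^\times\times\Delta_\A^\times/\tK\tK_\infty : x^*sx\in\tC\tK_\infty\}.
\]
We compare the parts $\mathcal F_P$ and $\tilde{\mathcal F}_P$ on which $\gamma$, respectively $\gamma(s)$, has a given polynomial $P$. Assume that one of them is nonempty. Then $c_v$ is defined at every finite place, by Lemma~\ref{LM:matching}(ii).

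Since $\Delta$ is a division algebra, $P=P_0^m$ with $P_0$ irreducible. Let $L=k'[T]/(P_0)$, and let $L_0$ be the fixed field of the bar, so that $L=L_0\otimes_kk'$. The $c_v$ define a finite idele of $L$. By Hilbert's Theorem 90 there is $c\in L^\times$ with $c/\bar c=T$, and $u=(c_v/c)_v$ is a finite idele of $L_0$. We claim that $c$ can be chosen so that
\begin{equation}\label{EQ:norm}
c_v=c\,z_v\bar z_v\quad\text{for all finite $v$, where $(z_v)$ is a finite idele of $L$.}
\end{equation}
In characteristic $0$, all complex roots of $P$ have absolute value $1$, so $L$ is a CM field with real subfield $L_0$. Every finite idele of $L_0$ is then a norm up to an element of $L_0^\times$. In positive characteristic, the quadratic character of $L/L_0$ takes the value
\[
\omega(N_{L_0/k}u)=\prod_v\omega_v(N_{L/k'}c_v)
\]
at $u$, and each factor is $1$. For $v\notin S$, this is because $c_v$ is a unit. For $v\in S$, it follows from the choice of $r$ and from the fact that the exponents in $\beta_P$ are divisible by the order of $\omega$. Class field theory now gives \eqref{EQ:norm}.

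Apply \eqref{EQ:pairs} over $k$ with this $c$. By \eqref{EQ:norm}, we have
\[
s\,c_v(\gamma)^{-1}=(z_v(\gamma)^{-1})^*\,h\,z_v(\gamma)^{-1}.
\]
Corollary~\ref{CR:local}, followed by left multiplication by $z_v(\gamma)^{-1}$, therefore identifies $\tilde{\mathcal F}_P$ with the set of $\Delta^\times$-orbits of quadruples $(h,\gamma,y,x_\infty)$. Here $(h,\gamma)$ is a global pair as in \eqref{EQ:pairs}, and
\[
y\in\Delta^\times_{\A_f}/K,\qquad y^*hy=1,\qquad y^{-1}\gamma y\in C,\qquad x_\infty^*\,h\,c(\gamma)\,x_\infty\in\tK_\infty .
\]
We now use the Hasse principle: hermitian forms for a unitary involution over a global field are classified by their localizations, which are subject only to the product formula for the discriminant; see \cite[Ch.~10]{Sch} and \cite{Har}. In positive characteristic, it shows that $h$ is congruent to $1$. Hence $\tilde{\mathcal F}_P\cong\mathcal F_P$, and we are done.

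In characteristic $0$, fix $\gamma$ using the Skolem--Noether Theorem. Its centralizer $B$ has degree $m$ over $L$, and the elements $h$ are the hermitian forms of rank one over $B$. Let $\mathbf I_h$ be the corresponding unitary group, viewed over $k$. Let $(m-i_w,i_w)$ be the signatures of $h$ on the eigenspaces of $\gamma$, where $w$ ranges over the $nd/m$ real places of $L_0$. The possible $x_\infty$ form the symmetric space $\mathcal X_h$ of $\prod_w\mathrm U(m-i_w,i_w)$. So $h$ contributes $\mathbf I_h(k)\bs(\mathcal X_h\times Y_h)$, where $Y_h$ is the set of possible $y$.

Sort the $B^\times$-classes of $h$ into families with the same localizations at all finite places. Within a family, the group $\mathbf I_h(\A_f)$ and its action on $Y_h$ are independent of $h$. If $Y_h\neq\emptyset$, then $h$ is congruent to $1$ in $\Delta_v$ for all finite $v$, so $\sum_wi_w$ is even by the product formula. By the Hasse principle, the family contains exactly one class for each tuple $(i_w)$ with even sum. Its positive definite member is congruent to $1$ in $\Delta$. The contributions of these definite members make up $\mathcal F_P$.

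The groups $\mathbf I_h$ are inner forms of one another, so they have the same Tamagawa number \cite{Kot88}. By Hirzebruch's proportionality principle, the Euler characteristic contributed by $h$ is therefore the cardinality contributed by the definite member, multiplied by
\[
\prod_w(-1)^{i_w(m-i_w)}\binom m{i_w}.
\]
The sign is $(-1)^{(m-1)\sum i_w}=1$. The sum of these products over all tuples with even sum is $2^{nd-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:A}]
The number $\tr(\cT_a^j\mid\C^X)$ is the sum of the $j$-th powers of the eigenvalues of $\cT_a$, counted with positive multiplicities. The sequences $(\lambda^j)_{j\geq1}$ with $\lambda\neq0$ are linearly independent. By Lemma~\ref{LM:spectral} and Proposition~\ref{PR:comparison}, every eigenvalue thus satisfies $|\lambda|\leq\delta^{1/2}$ or $|\lambda|=\delta$. As $r$ is arbitrarily large, Lemma~\ref{LM:sufficient} applies.
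\end{proof}

\section{Closed Orbits}\label{sec:orbits}

We turn to non-existence. Here $\bG$ is absolutely simple and adjoint, has $F$-rank at least $2$, and is not of type $A$. Let $\Gamma$ be a cocompact lattice in $G$.

\subsection{Arithmeticity}\label{subsec:arith}

By the theorems of Margulis \cite[Ch.~IX]{Mar91} and Venkataramana \cite{Ven}, $\Gamma$ is arithmetic. The group over a global field from which it arises is anisotropic and not of type $A$. No such group exists in positive characteristic \cite{Har}, so $F$ has characteristic $0$.

We may therefore assume that $\bG$ is defined over a totally real field $k$ of degree $d$, that $F=k_\eta$ for a place $\eta$, and that $\bG(k_\infty)$ is compact. Moreover, $\Gamma$ is a subgroup of $\bG(k)$ commensurable with the points of $\bG$ over the ring of $\{\eta\}$-integers. We do not assume that it is a congruence subgroup.

\subsection{An Eigenfunction}

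Let $\bH$ be a connected $k$-subgroup of $\bG$. It is anisotropic, so $\Gamma\cap H$ is cocompact in $H$. Write $\fg=\fh\oplus\fq$, orthogonally for the Killing form $\langle~,~\rangle$.

\begin{prp}\label{PR:orbit}
Suppose that there are a cocharacter $\mu$ of $\bH_F$ and $\xi\in\fq^0$ with
\begin{equation}\label{EQ:H}
[\fh^+,\xi]=\fq^+,\qquad 0<\dim\fq^+<\dim\fh^+ .
\end{equation}
Then $\Gamma$ is not completely Ramanujan.
\end{prp}

\begin{proof}
Let $a=\mu(\varpi)$. By \eqref{EQ:H}, $1<\delta_\fq<\delta_\fh$. Since $\delta=\delta_\fh\delta_\fq$, the number $\lambda=\delta_\fq^{-1}$ lies strictly between $\delta^{-1/2}$ and $1$.

Fix a nontrivial character $\psi$ of $F$, and put $B(Y,X)=\langle\xi,[Y,X]\rangle=\langle Y,[X,\xi]\rangle$. Choose graded lattices $\cL\subseteq\fh^+$, $\Lambda^0\subseteq\fq^0$ and $\Lambda^+\subseteq\fq^+$. By \eqref{EQ:H},
\[
\Lambda^-=\{Y\in\fq^- : \psi(B(Y,\cL))=1\}
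\]
is a graded lattice in $\fq^-$. Put $\Lambda=\Lambda^-\oplus\Lambda^0\oplus\Lambda^+$.

Let $o$ be the base point of $H\bs G$, and let $\epsilon\in F^\times$ be small. For $\Phi\in C_c^\infty(\fq)$, define $\varphi[\Phi]\in C_c^\infty(H\bs G)$ by
\[
\varphi[\Phi](o\exp\epsilon Y)=\psi\big(\epsilon^{-1}\langle\xi,Y\rangle-\tfrac12B(Y^-,Y^+)\big)\,\Phi(Y)
\]
near $o$, and by $0$ elsewhere. Only finitely many $\Phi$ will occur, and $\epsilon$ is taken small enough for all of them. Since $a$ lies in $H$ and fixes $\xi$, we have $a\varphi[1_\Lambda]=\varphi[1_{\Ad(a)\Lambda}]$.

Let $X=X_\fh+X_\fq\in\cL\oplus\Lambda^+$, and let $Y$ range over a compact set. The Campbell--Hausdorff formula gives $o\exp(\epsilon Y)\exp(\epsilon X)=o\exp(\epsilon Y')$, where $Y'$ is the $\fq$-component of
\[
Y+X_\fq+\tfrac{\epsilon}{2}\big([Y,X]-[X_\fh,Y+X_\fq]\big)+O(\epsilon^2).
\]
As $\xi$ is orthogonal to $\fh$ and to $\fg^+$, it follows that
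\[
\epsilon^{-1}\langle\xi,Y'-Y\rangle=B(Y^-,X_\fh)+\tfrac12B(Y^-,X_\fq)+O(\epsilon).
\]
The second term is cancelled by the quadratic term in the definition of $\varphi$. Therefore
\[
\exp(\epsilon X)\,\varphi[\Phi]=\varphi\big[\,Y\mapsto\psi(B(Y^-,X_\fh))\,\Phi(Y+X_\fq)\,\big].
\]
Take $\Phi=1_{\Ad(a)\Lambda}$ and average over $X$. The average over $X_\fh$ cuts the support in $\fq^-$ down from $\Ad(a)\Lambda^-$ to $\Lambda^-$. The average over $X_\fq$ replaces $1_{\Ad(a)\Lambda^+}$ by $\delta_\fq^{-1}1_{\Lambda^+}$. So for the group $U_0=\exp\epsilon(\cL\oplus\Lambda^+)$ and for $\varphi=\varphi[1_\Lambda]$, we have $e_{U_0}a\varphi=\lambda\varphi$.

The orbit $o\Gamma$ is closed and discrete, because $\Gamma\cap H$ is cocompact in $H$. Hence $f(g)=\sum_{x\in o\Gamma}\varphi(xg)$ is a locally constant function on $\Gamma\bs G$ satisfying \eqref{EQ:bad}. For small $\epsilon$, the support of $\varphi$ meets $o\Gamma$ only at $o$, so $f(1)=1$. Now apply Lemma~\ref{LM:obstruction}.
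\end{proof}

\subsection{Finding The Subgroup}

\begin{thm}\label{TH:most}
If $\bG$ is not of type $D_4$ or $E_6$, then $\Gamma$ is not completely Ramanujan.
\end{thm}

\begin{proof}
We verify \eqref{EQ:H}. Suppose first that $\bG$ is of type $B_n$ ($n\geq2$), $C_n$ ($n\geq3$) or $D_n$ ($n\geq5$). Then $\fg$ is the Lie algebra $\mathfrak u(V_F)$ of the isometry group of a space $V$ over $D$. Here either $D=k$ and $V$ is quadratic, or $D$ is a quaternion algebra and $V$ is hermitian or skew-hermitian of rank $n$.

There is an orthogonal decomposition $V_F=vD_F\perp wD_F\perp V'$, with nondegenerate summands, in which the special isometry group of $V'$ is semisimple and isotropic. When $D=k$, take $v$ and $w$ orthogonal to a hyperbolic plane. The same works when $D_F$ is a division quaternion algebra, since then $n\geq4$ by the assumption on the rank. When $D_F\cong\mathrm M_2(F)$, use Morita equivalence to remove two nondegenerate planes from a symplectic space of dimension at least $6$, or from the complement of a hyperbolic plane in a quadratic space of dimension at least $10$. The isometry class of $v^\perp$ is locally constant in $v$, so we may take $v\in V$.

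Let $\bH$ be the connected stabilizer of $vD$. Evaluation at $v$ identifies $\fq$ with $v^\perp$. Let $\xi$ correspond to $w$, and let $\mu$ be a nontrivial cocharacter of the isometry group of $V'$. Then $\fq^+=V'^+$ and $\fh^+=\mathfrak u(V')^+\oplus V'^+$. The map $X\mapsto Xw$ carries the second summand onto $\fq^+$, and both summands are nonzero. This gives \eqref{EQ:H}.

\smallskip

Suppose now that $\bG$ is of type $G_2$, $F_4$, $E_7$ or $E_8$. By the Hasse principle \cite[Ch.~6]{PR}, it splits over any totally imaginary quadratic extension $k'$ that splits its Tits algebra. The intersection of a Borel $k'$-subgroup with its Galois conjugate contains a maximal $k$-torus. This torus splits over $k'$ and is anisotropic, so the Galois group acts on its roots by $-1$. Thus every closed root subsystem defines a $k$-subgroup of maximal rank. We take $\bH$ of type
\[
A_2\subset G_2,\qquad B_4\subset F_4,\qquad E_6T_1\subset E_7,\qquad E_7A_1\subset E_8 .
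\]
By the list of $p$-adic indices \cite{Tit}, the highest coroot of the largest simple factor of $\bH$ is conjugate to a cocharacter $\mu$ defined over $F$. (The factor $A_2$ splits over a quadratic extension, so it is quasi-split over $F$.) The first condition in \eqref{EQ:H} is Zariski open in $\xi\in\fq^0$, so we may check \eqref{EQ:H} over an algebraic closure.

For $G_2$, the space $\fq$ is the sum of the standard representation of $\mathrm{SL}_3$ and its dual. Take $\mu(z)=\mathrm{diag}(z,z^{-1},1)$ and $\xi=e_3+e_3^*$. Then $\dim\fh^+=3$, and $[\fh^+,\xi]=\fq^+$ is spanned by $e_1$ and $e_2^*$.

The other three pairs are the symmetric pairs FII, EVII and EIX. The centralizer $\mathfrak m\subseteq\fh$ of a Cartan subspace $\mathfrak c\subseteq\fq$ has semisimple type $B_3$, $D_4$ and $D_4$, respectively. After conjugating in $\bH$, we may assume that $\mu$ is the coroot of a long root of $\mathfrak m$. For regular $\xi\in\mathfrak c$, we have $\fq=\mathfrak c\oplus[\fh,\xi]$, and the centralizer of $\xi$ in $\fh$ is $\mathfrak m$. Hence $[\fh^+,\xi]=\fq^+$ and $\dim\fh^+-\dim\fq^+=\dim\mathfrak m^+>0$. Also $\fq^+\neq0$, because $\fq$ generates $\fg$.
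\end{proof}

\section{Minimal Representations}\label{sec:minimal}

This chapter proves the following theorem. We keep the setting of \ref{subsec:arith}.

\begin{thm}\label{TH:exceptional}
If $\bG$ is of type $D_4$ or $E_6$, then $\Gamma$ is not completely Ramanujan.
\end{thm}

From now until the end of the chapter, we replace $\bG$ by its simply connected cover and $\Gamma$ by its preimage in the new group $G$. The new space $\Gamma\bs G$ is open in the old one, and functions on it can be extended by zero. By Lemma~\ref{LM:obstruction}, it is thus enough to find a nonzero solution of \eqref{EQ:bad} on the new space.

Let $\bE$ be the simply connected $\Q$-group that is split at all primes and has the following real form: the hermitian form of $E_7$ if $\bG$ is of type $D_4$, and the quaternionic form of $E_8$ if $\bG$ is of type $E_6$. We also view $\bE$ as a group over $k$. A maximal compact subgroup of $\bE(\R)$ has a normal subgroup $C$ of type $E_6$, respectively $E_7$. Whenever two alternatives are listed below, they refer to these two cases in this order.

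\subsection{An Embedding}

\begin{lem}\label{LM:embedding}
There is a $k$-embedding $\bG\to\bE$, whose image is a root subsystem subgroup over $\bar k$, such that $\bG(k_v)$ lies in a conjugate of $C$ at every real place $v$. The image meets the center of $\bE$ trivially.
\end{lem}

\begin{proof}
Let $\bE_0$ be the split form of $\bE$, and let $\bG_0$ be the derived group of its standard Levi subgroup of type $D_4$ or $E_6$. This group is simply connected and meets the center trivially. Its normalizer $\mathbf N$ fits into an exact sequence
\[
1\to\mathbf Z\to\mathbf N\to\Aut(\bG_0)\to1,
\]
where $\mathbf Z$ is $\mathrm{SL}_2^3$ or $\mathrm{SL}_3$. The group $\bG$ defines a class $g\in H^1(k,\Aut(\bG_0))$.

Let $v$ be real. The group $\bE_{k_v}$ is the twist of $\bE_0$ by a cocycle with values in $\bE_0$, since its Tits algebra is trivial. The group $C$ contains a compact subsystem subgroup of the type of $\bG_0$, and all subsystem subgroups of this type are conjugate over $\C$. We can therefore take the cocycle to have values in $\mathbf N$, in such a way that the twist of $\bG_0$ is this compact subgroup. Its class $z_v\in H^1(k_v,\mathbf N)$ lifts $g_v$.

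The obstruction to lifting $g$ to $\mathbf N$ lies in the non-abelian $H^2$ of a form of $\mathbf Z$. For a semisimple simply connected group over a number field, such a class is neutral as soon as it is neutral at the real places \cite[\S6]{Bor}. So $g$ lifts to some $z\in H^1(k,\mathbf N)$. At a real place, $z$ and $z_v$ differ by a class in $H^1(k_v,{}_z\mathbf Z)$. The map $H^1(k,{}_z\mathbf Z)\to\prod_{v\mid\infty}H^1(k_v,{}_z\mathbf Z)$ is onto \cite[Ch.~6]{PR}, so we may assume that $z$ localizes to $z_v$ for all real $v$.

Now $\bG\cong{}_z\bG_0\subseteq{}_z\bE_0$. By Kneser's Theorem, ${}_z\bE_0$ is split at all finite places. It is thus locally isomorphic to $\bE$ everywhere, and the Hasse principle for adjoint groups gives ${}_z\bE_0\cong\bE$.
\end{proof}

\subsection{Automorphic Realization}

For a finite place $v$, let $\Pi_v$ be the minimal representation of the split group $\bE(k_v)$. It is irreducible, unitary and spherical. We use two of its properties; see \cite{Sav} and \cite{GS}.
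\begin{enumerate}
\item[(P1)] Its Iwahori-fixed vectors form the reflection representation of the Iwahori--Hecke algebra. This space has dimension $\mathrm{rank}\,\bE+1$, and each minimal parahoric subgroup above the Iwahori subgroup fixes a hyperplane in it.
\item[(P2)] Let $N$ be the unipotent radical of a Heisenberg parabolic subgroup, with center $Z$, and let $\psi$ be a nontrivial character of $Z$. The twisted coinvariants $(\Pi_v)_{Z,\psi}$ form the irreducible smooth representation of $N$ with central character $\psi$.
\end{enumerate}
By (P1), each maximal parahoric subgroup has a nonzero fixed vector. Since $\bE$ is simply connected, \emph{every compact subgroup of $\bE(k_v)$ fixes a nonzero vector of $\Pi_v$}.

\begin{prp}\label{PR:automorphic}
The representation $\bigotimes'_{v\nmid\infty}\Pi_v$ of $\bE(\A_f)$ embeds in the space of smooth functions on $\bE(k)\bs\bE(\A)$ that are right invariant under $C$ at every real place.
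\end{prp}

\begin{proof}
For $k=\Q$ this is known in the following form; see \cite{Kim}, \cite{HS} and \cite[\S5]{Pol2} for $E_7$, and \cite{Gan}, \cite{GS} and \cite[\S2.2]{Pol1} for $E_8$. Let $\mathbf P$ be the maximal parabolic subgroup whose Levi factor has type $E_6$ or $E_7$, and let $\nu$ be its fundamental weight. The unnormalized induction of $|\nu|^s$ has a $C$-invariant flat section $f_\infty$ at the real place, the one of weight $4$. The Eisenstein series formed from $f_\infty$ and the spherical sections has a simple pole at $s_0=14$, respectively $s_0=24$. Its residue is square-integrable and generates the minimal representation at each prime.

Over $k$, we use $f_\infty$ at all $d$ real places. The poles of the Eisenstein series are those of its constant term along a minimal parabolic subgroup. This is a sum over minimal coset representatives $w$ in the relative Weyl group, which has type $C_3$ or $F_4$. Up to a unit, the term of $w$ is the product of $(M_\infty(w,s)f_\infty)^{\otimes d}$, a spherical vector, and one factor for each relative root in the unipotent radical of $\mathbf P$ that is inverted by $w$. Long and short roots have multiplicities $1$ and $8$, and by the Gindikin--Karpelevich formula their factors are
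\[
\frac{\zeta_k(z)}{\zeta_k(z+1)}\qquad\text{and}\qquad\frac{\zeta_k(z)\,\zeta_k(z-3)}{\zeta_k(z+1)\,\zeta_k(z+4)} .
\]
Here $\zeta_k$ is the Dedekind zeta function, and $z$ is the average of $\langle s\nu-\rho,\beta^\vee\rangle$ over the absolute roots $\beta$ above the given root. At $s_0$ the values of $z$ are as follows.
\[
\begin{array}{c|l|l}
 & \text{long roots} & \text{short roots}\\ \hline
E_7 & 13,\ 5,\ -3 & 9,\ 5,\ 1\\
E_8 & 23,\ 22,\ 19,\ 14,\ 13,\ 6,\ 5,\ -3,\ -4 & 18,\ 14,\ 10,\ 9,\ 5,\ 1
\end{array}
\]
The factors with $z=1,-3,-4$ have orders $d-1,-d,d$ at $s_0$, and the others have order $0$. The real operator $M_\infty(w,s)$ is a composite of operators of rank one. These converge when $z>0$. For the even principal series of $\mathrm{SL}_2(\R)$, they are holomorphic at $z=-3$ and have at most a simple pole at $z=-4$.

The root with $z=-3$ is the sum of the root with $z=1$ and a positive root of the Levi factor. Hence $w$ inverts the former only if it inverts the latter. Put $\epsilon_w=1$ if $w$ inverts the root with $z=1$, and $\epsilon_w=0$ otherwise. We conclude that the term of $w$ has order $d\,m_w-\epsilon_w$, where $m_w\geq0$ is an integer independent of $k$. So the set of terms having a pole is independent of $k$, and these poles are simple.

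A term with a pole must invert the root with $z=-3$. There is one such $w$ for $E_7$. For $E_8$ there are two, which differ by the reflection with $z=-4$ and so have different exponents. No cancellation occurs. The residue over $k$ is therefore nonzero and has the same exponents as the residue over $\Q$, so it is square-integrable by Langlands' criterion \cite[I.4.11]{MW95}. It is a spherical Hecke eigenform with the Satake parameter of $\Pi_v$ at each finite $v$. Being square-integrable, it generates $\bigotimes'\Pi_v$.
\end{proof}

After a right translation at the real places, we may assume by Lemma~\ref{LM:embedding} that these functions are right invariant under $\bG(k_\infty)$.

\subsection{Eigenvectors}

We now work over $F$ and write $\Pi=\Pi_\eta$. By \cite{Tit}, the highest coroot $\alpha^\vee$ of $\bG$ is conjugate to a cocharacter $\mu$ defined over $F$. Let $a=\mu(\varpi)$. The derived algebra $\fl$ of $\fe^0$ is split, of type $D_6$ or $E_7$. Let $V^\pm\subseteq\fe$ be the spaces of weight $\pm1$, and put $V_G^\pm=V^\pm\cap\fg$. The spaces of weight $\pm2$ are lines contained in $\fg$. Let $r$ be the rank on $V^\pm$ of a minimal nilpotent element of $\fl$. We have:
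\[
\begin{array}{c|c|c|c|c}
\bG & \dim V^\pm & \dim V_G^\pm & r & \delta=\delta_\fg\\ \hline
D_4 & 32 & 8 & 8 & q^{10}\\
E_6 & 56 & 20 & 12 & q^{22}
\end{array}
\]
In both cases, $\delta^{-1/2}<q^{-r/2}<1$.

\begin{lem}\label{LM:position}
There is a minimal nilpotent $\xi\in\fl$ with $[\fg^\pm,\xi]=[\fe^\pm,\xi]$.
\end{lem}

\begin{proof}
We need $\xi$ to have rank $r$ on $V_G^+$ and on $V_G^-$. This condition is Zariski open, and the $F$-points of the minimal orbit are dense, so we may pass to an algebraic closure. It is enough that the orthogonal projection $\xi_\fg$ of $\xi$ to $\fg$ have rank $r$ on these spaces, because $[X,\xi]_\fg=[X,\xi_\fg]$ for $X\in\fg$.

Let $\Psi$ be a subsystem of type $A$ in the roots of $\fl$ that contains no root of $\fg$. A nilpotent matrix of rank one can have any diagonal of trace zero. So for any $h$ in the span of the coroots of $\Psi$, there is a minimal nilpotent $\xi$ with $\xi_\fg=h_\fg$. It remains to choose $\Psi$ and $h$ so that $r$ of the weights of $V_G^\pm$ do not vanish on $h$.

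For $D_4$, we can choose coordinates on $D_6$ in which the positive roots of $\fg\cap\fl$ are $e_1-e_2$, $e_3-e_4$ and $e_5-e_6$. The weights of $V_G^\pm$ are the eight signed half-sums of these. Take $\Psi=\{\pm e_i\pm e_j: i\neq j\in\{1,3,5\}\}$, of type $A_3$, and $h=e_1$. No weight vanishes on $h$.

For $E_6$, we have $\fg\cap\fl=\mathfrak{sl}_6$ and $V_G^\pm\cong\wedge^3F^6$, and $\fl$ is the sum of $\mathfrak{sl}_6\oplus\mathfrak{sl}_3$, of $\wedge^2F^6\otimes F^3$ and of its dual. Let $e_i$ and $f_j$ be the weights of $F^6$ and $F^3$. The roots $e_1+e_2+f_1$, $e_3+e_4+f_2$ and $e_5+e_6+f_3$ span a system $\Psi$ of type $A_2$. The difference $h$ of the first two has $h_\fg=\mathrm{diag}(1,1,-1,-1,0,0)$, which has rank $12$ on $\wedge^3F^6$.
\end{proof}

Complete $\xi$ to a root $\mathfrak{sl}_2$-triple in $\fl$, with coroot $\beta^\vee$. This gives a grading $\fe=\bigoplus_{i=-2}^2\fe_i$ with $\xi\in\fe_{-2}$. The element $\tau=\beta^\vee(\varpi)$ commutes with $a$. Put $W=\fe_1$, $N=\exp(\fe_1\oplus\fe_2)$ and $Z=\exp\fe_2$. The subspaces $W^\pm$ have $\mu$-weight $\pm1$ and dimension $r$, and are isotropic for the symplectic form on $W$. Lemma~\ref{LM:position} says that
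\begin{equation}\label{EQ:onto}
\text{the projections $\fg^\pm\to W^\pm$, $X\mapsto X_1$, are onto.}
\end{equation}
Choose a graded lattice $\cL\subseteq\fg^+$, let $\Lambda\subseteq W^+$ be its image, and let $N_0=\exp\Lambda$.

\begin{lem}\label{LM:Weil}
There is $0\neq\phi\in\Pi$ with $e_{N_0}a\phi=\lambda\phi$, where $|\lambda|=q^{-r/2}$.
\end{lem}

\begin{proof}
By (P2), $\Pi_{Z,\psi}=C_c^\infty(W^-)\otimes\omega^0$, where $\omega^0$ is the Heisenberg representation attached to $W^0$. Here $W^-$ acts by translations and $W^+$ by multiplication by characters. The derived group of the centralizer of $\beta^\vee$ acts on this space. It is perfect, so it preserves the $N$-invariant inner product, which is unique up to a scalar. This group contains $a$, which fixes $W^0$. By Schur's Lemma, $a$ acts as a unitary dilation of the first factor.

Let $\Lambda'\subseteq W^-$ be the annihilator of $\Lambda$, and let $0\neq u\in\omega^0$. Then
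\[
a(1_{\Lambda'}\otimes u)=\lambda\,1_{\varpi^{-1}\Lambda'}\otimes u
\]
with $|\lambda|=q^{-r/2}$, while $e_{N_0}$ is multiplication by $1_{\Lambda'}$. Lift $1_{\Lambda'}\otimes u$ to $\phi_1\in\Pi$. The vector $e_{N_0}a\phi_1-\lambda\phi_1$ vanishes in $\Pi_{Z,\psi}$. It is therefore killed by the projection $e$ onto the $\psi$-eigenspace of some compact open subgroup of $Z$. As $e$ commutes with $a$ and $N_0$, we can take $\phi=e\phi_1$.
\end{proof}

Call $\phi'\in\Pi$ an \emph{eigenvector} if $e_{U_0}a\phi'=\lambda\phi'$ for some $U_0\leq U^+\leq G$ as in Lemma~\ref{LM:obstruction}.

\begin{prp}\label{PR:open}
There are $n_0\geq1$ and a compact open subgroup $J\leq\bE(F)$, adapted to $\beta^\vee$ and fixing $\phi$, with the following property. For every $g$ in
\[
\Sigma=\bigcup_{n\geq n_0}J\tau^nJ,
\]
the vector $g\phi$ is a $G$-translate of an eigenvector.
\end{prp}

\begin{proof}
Let $M$ be the centralizer of $\mu$ in $\bE(F)$, and let $Q$ be the parabolic subgroup with Lie algebra $\fe_{\leq0}$. By \eqref{EQ:onto}, $\fe=\fg+\fe^0+\fe_{\leq0}$. So if $J$ is small, each of its elements is a product $g_1g_2g_3$ with $g_1\in G$, $g_2\in M$ and $g_3\in Q$, all close to $1$. The elements $\tau^{-n}g_3\tau^n$, $n\geq0$, remain close to $1$ and thus fix $\phi$. It suffices to show that $g_2\tau^n\phi$ is an eigenvector for all $g_2\in M$ close to $1$ and all $n\geq n_0$.

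For large $n$, the set $U_n=\exp(\varpi^n\cL)$ is a group. Let $X\in\cL$ and $X'=\Ad(g_2^{-1})X$. Then $X'\in\fe^+\subseteq\fe_{-1}\oplus\fe_0\oplus\fe_1$, and
\[
\tau^{-n}g_2^{-1}\exp(\varpi^nX)\,g_2\tau^n=\exp\big(X'_1+\varpi^nX'_0+\varpi^{2n}X'_{-1}\big).
\]
For $n\geq n_0$, uniformly in $X$ and $g_2$, this element acts on the smooth vector $a\phi$ as $\exp X_1'$ does. For $g_2$ close to $1$, the linear map $X\mapsto X'_1$ carries $\cL$ onto $\Lambda$. Since $a$ commutes with $g_2$ and $\tau$, we get
\[
e_{U_n}a\,g_2\tau^n\phi=g_2\tau^ne_{N_0}a\phi=\lambda\,g_2\tau^n\phi .\qedhere
\]
\end{proof}

\subsection{Non-Vanishing}

The group $\Gamma_1=\Gamma\cap\bG(k)$ is arithmetic and has finite index in $\Gamma$. Let $\gamma_1,\dots,\gamma_t$ represent $\Gamma_1\bs\Gamma$. The closure of $\Gamma_1$ in $\bE(\A_f^\eta)$ is compact, so it lies in a compact open subgroup $K^\eta=\prod_{v\neq\eta}K_v$. By (P1), there is a nonzero $K^\eta$-fixed vector $\phi^\eta\in\bigotimes'_{v\neq\eta}\Pi_v$. By strong approximation,
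\[
\mathcal X:=\bE(k)\bs\bE(\A)/K^\eta=\Gamma_{\bE}\bs\big(\bE(k_\infty)\times\bE(F)\big),\qquad\Gamma_{\bE}=\bE(k)\cap K^\eta,
\]
and every $\bE(F)$-orbit in $\mathcal X$ is dense. Put $x_i=\Gamma_{\bE}(1,\gamma_i)$ and $x=(x_1,\dots,x_t)\in\mathcal X^t$. Let $\bE(F)$ act diagonally on $\mathcal X^t$.

\begin{lem}\label{LM:dense}
The set $x\Sigma$ is dense in $\mathcal X^t$.
\end{lem}

\begin{proof}
Since $J$ is adapted, $J\tau^mJ\tau^nJ=J\tau^{m+n}J$. So $\Sigma$ is a closed, compactly generated semigroup, and it generates $\bE(F)$ as a group.

We use the theorem of Benoist and Quint \cite[\S1.2]{BQ}. It concerns the quotient of a product of real and $p$-adic algebraic groups by a lattice, and a closed, compactly generated subsemigroup whose adjoint image has semisimple Zariski closure with no anisotropic factors. It states that every orbit closure of the semigroup is an orbit, of finite invariant volume, of a closed subgroup containing the semigroup. Thus $\overline{x\Sigma}=xS$, where the closed subgroup $S$ contains the diagonal copy of $\bE(F)$, and the stabilizer $S_x$ is a lattice in $S$.

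Let $\mathfrak s\subseteq\fe^t$ be the $\Q_p$-Lie algebra of $S\cap\bE(F)^t$, where $p$ is the residue characteristic of $F$. For $i\neq j$, the projection of $\mathfrak s$ to the factors $i$ and $j$ contains the diagonal. As $\fe$ is simple over $\Q_p$, this projection is the diagonal or all of $\fe^2$.

Suppose that it is the diagonal. Since $S$ normalizes $\mathfrak s$, the $\eta$-components of any $g\in S$ satisfy $\Ad g_i=\Ad g_j$. If $g\in S_x$, then $\gamma_ig_i\gamma_i^{-1}$ and $\gamma_jg_j\gamma_j^{-1}$ lie in $\bE(k)$. The map $g\mapsto g_i$ sends $S$ onto $\bE(F)$, so the closure of the image of $S_x$ has finite covolume. This image is Zariski dense, by Borel's Density Theorem. Hence conjugation by $\gamma_j\gamma_i^{-1}$ sends a Zariski dense set of $k$-points of the adjoint group of $\bE$ to $k$-points, and is defined over $k$. By Lemma~\ref{LM:embedding}, $\bG$ embeds in that adjoint group. So $\gamma_j\gamma_i^{-1}\in\bG(k)\cap\Gamma=\Gamma_1$, a contradiction.

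All projections to pairs of factors are therefore onto. Since $\fe$ is perfect, it follows that $\mathfrak s=\fe^t$. Then $S$ meets each factor $\bE(F)$ in an open normal subgroup, so it contains $\bE(F)^t$, whose orbits are dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:exceptional}]
For $\phi'\in\Pi$, let $\vartheta_{\phi'}$ be the continuous function on $\mathcal X$ attached to $\phi'\otimes\phi^\eta$ by Proposition~\ref{PR:automorphic}. It is right invariant under $\bG(k_\infty)$, so $g\mapsto\vartheta_{\phi'}(1,g)$ is left invariant under $\Gamma_1$. Hence
\[
\Theta_{\phi'}(g)=\sum_{i=1}^t\vartheta_{\phi'}(x_ig),\qquad g\in\bE(F),
\]
is left invariant under $\Gamma$. The map $\phi'\mapsto\Theta_{\phi'}$ is $\bE(F)$-equivariant.

Let $\phi$ be as in Lemma~\ref{LM:Weil}. The continuous function $(y_i)\mapsto\sum_i\vartheta_\phi(y_i)$ on $\mathcal X^t$ is nonzero, as one sees on the diagonal. By Lemma~\ref{LM:dense}, there is $g\in\Sigma$ with $\Theta_\phi(g)\neq0$. By Proposition~\ref{PR:open}, $g\phi=g_1\phi'$ for some $g_1\in G$ and some eigenvector $\phi'$. Then $\Theta_{\phi'}(g_1)=\Theta_\phi(g)\neq0$. So the restriction of $\Theta_{\phi'}$ to $G$ is a nonzero solution of \eqref{EQ:bad}.
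\end{proof}

\section{Ramanujan Complexes}\label{sec:main}

We return to the setting of the introduction and combine the preceding chapters.

\subsection{The Classification}

\begin{thm}\label{TH:main}
Let $\bG$ be an absolutely simple adjoint isotropic group over a non-archimedean local field $F$, let $G=\bG(F)$, and let $\cB$ be its building.
\begin{enumerate}
\item[(i)] If $\bG$ is of type $A$, then $G$ has cocompact lattices $\Gamma_0\supseteq\Gamma_1\supseteq\cdots$, normal in $\Gamma_0$ and with trivial intersection, such that every $\Gamma_i\bs\cB$ is a completely Ramanujan $G$-quotient.
\item[(ii)] If $\bG$ is not of type $A$ and $\dim\cB\geq2$, then no cocompact lattice in $G$ is completely Ramanujan.
\end{enumerate}
In particular, when $\dim\cB\geq2$, the building has a finite completely Ramanujan $G$-quotient if and only if it has infinitely many, if and only if $\bG$ is of type $A$.
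\end{thm}

\begin{proof}
(i) Use the notation of Theorem~\ref{TH:A}. The group $\bU(k)\cap K^\eta$ is a cocompact arithmetic lattice in $\bU(F)$, and its image $\Gamma$ is a cocompact lattice in $G$. The image $G^+$ of $\bU(F)$ is open and of finite index in $G$. The representation $\LL(\Gamma\bs G^+)$ embeds in $\LL(\bU(k)\bs\bU(\A_f)/K^\eta)$, so it is a sum of tempered representations and characters. Inducing to $G$, we see that $\Gamma$ satisfies (R).

Now shrink $K^\eta$ through the principal congruence subgroups at one finite place other than $\eta$ and $\theta$. This gives a chain of lattices satisfying (R), normal in the first one and with trivial intersection. By \cite[Cor.~3.12]{Fir}, all but finitely many of them define $G$-quotients of $\cB$, and we discard the others.

(ii) This follows from \ref{subsec:arith} together with Theorems~\ref{TH:most} and~\ref{TH:exceptional}.
\end{proof}

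\begin{remark}
The failure in (ii) does not become small for any choice of lattice. The eigenvalue $\lambda$ that we construct exceeds the tempered bound $\delta^{-1/2}$ by the factor $(\delta_\fh/\delta_\fq)^{1/2}\geq q^{1/2}$ in Chapter~\ref{sec:orbits}, and by the factor $q$ or $q^5$ in Chapter~\ref{sec:minimal}.
\end{remark}

\subsection{A Remark about The Hypotheses}\label{subsec:limits}

Two questions are not settled here. The first concerns the groups of rank $1$ that are not of type $A$; these have types $C_2$, $C_3$, $D_4$ and $D_5$. They contain non-arithmetic lattices, to which our arguments do not apply.

The second concerns the weaker Ramanujan properties that involve only spherical or Iwahori-fixed vectors. Part (i) of Theorem~\ref{TH:main} implies them. The eigenfunctions behind part (ii), however, are fixed only by small compact open subgroups of $G$. So part (ii) does not decide which buildings outside type $A$ have quotients that are Ramanujan in one of these weaker senses.

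\end{document}
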